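\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}

\title[Local maxima of eigenvalues on the 2-sphere]{Local maxima of Laplace eigenvalues on the 2-sphere and unramified harmonic maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{58J50, 53C43, 58E20}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caJ}{\mathcal{J}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caS}{\mathcal{S}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\zb}{{\bar z}}
\newcommand{\db}{\bar\partial}

\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{abstract}
We determine, for every $k$, all metrics on the 2-sphere which locally maximise
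the product of the $k$-th Laplace eigenvalue and the area. They exist if and
only if $k$ is a perfect square $m^2$. In that case they are, up to scale,
the metrics of the minimal spheres in $S^{2m}$ whose directrix is a rational
normal curve, and the value is $4\pi m(m+1)$. In particular the round metric
locally maximises the first eigenvalue of each of its levels.
\end{abstract}

\maketitle

\section{Introduction.}

Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$ be the Laplace eigenvalues
of a metric $g$ on $S^2$, and set $\bar\lambda_k(g)=\lambda_k(g)\,\mathrm{Area}(g)$.
Hersch \cite{Her} proved that $\bar\lambda_1\leq 8\pi$, with equality for the
round metric. After work of Nadirashvili \cite{Nad02}, Petrides \cite{Pet} and
Nadirashvili \& Sire \cite{NadS} on the cases $k=2,3$, it was shown by Karpukhin,
Nadirashvili, Penskoi \& Polterovich \cite{KNPP} that $\sup\bar\lambda_k=8\pi k$
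for all $k$. For $k\geq 2$ this supremum is not attained: it is approached as
the surface breaks into $k$ round spheres. On the other hand $\bar\lambda_k$
has many critical metrics, since these are the metrics of branched minimal
spheres in round spheres \cite{Nad96,ElSI}. This leaves the question of which
critical metrics are local maxima. As far as we know it has not been decided,
for any $k\geq 2$, whether a local maximum exists at all.

The aim of this article is to answer the question for all $k$. Every linearly
full minimal 2-sphere lies in an even dimensional sphere $S^{2m}$ and comes
from a holomorphic curve in $\CP^{2m}$, its directrix \cite{Cal,Bar}. Call it
unramified when the directrix is a rational normal curve. We will show that
\emph{the local maximisers of $\bar\lambda_k$ are exactly the metrics of the
unramified minimal spheres in $S^{2m}$ with $k=m^2$, up to scale.} So when $k$
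is not a square every metric can be improved by an arbitrarily small
perturbation. When $k=m^2$ we obtain a local form of Hersch's inequality,
\[
\lambda_{m^2}(g)\,\mathrm{Area}(g)\leq 4\pi m(m+1),
\]
valid near the round metric. For $m\geq 2$ equality holds along a family
which contains metrics that are not round.

The closest earlier work concerns the indices of a harmonic sphere. Ejiri
\cite{Eji} bounded the Morse index from below and computed it for the standard
immersions. Karpukhin \cite{Kar} proved an inequality between the index and
nullity of the energy and the number of small eigenvalues of the induced
metric; see also the recent preprint \cite{Ind}. Our proof of local maximality
rests on the fact that unramified spheres give equality in Karpukhin's
inequality. For the converse we must deal with eigenfunctions other than the
coordinate functions. For maps into $S^2$ these were related to the branch
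points by Montiel \& Ros \cite{MonR} and Ejiri \& Kotani \cite{EjiK}, and the
eigenfunctions with a pole which we use are modelled on theirs.

In section two we recall the harmonic sequence of a harmonic sphere. In section
three we compute the indices of an unramified sphere and use them to construct
test maps. Section four contains the main work. We derive a second order
condition for a local maximum, and we show that it fails if there is an extra
eigenfunction or a ramification point. In each case we exhibit a null vector
of the second variation which does not lie in its kernel. The classification
is assembled in section five.

\smallskip\noindent
\textbf{Notation.} We write $(\ ,\ )$ for the standard complex bilinear form on
$\C^{n+1}$. Orthogonal complements and projections refer to the Hermitian form
$(a,\bar b)$. For a local coordinate $z=x_1+ix_2$ on $S^2$ we write
$\partial=\partial/\partial z$ and $\db=\partial/\partial\zb$, or use subscripts.
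The round metric is $g_0$ and $\Delta\geq 0$ is its Laplacian. Integrals are
taken against the area form $dA$ of $g_0$, unless $d^2x=dx_1dx_2$ is written.

\section{Preliminaries.}

By uniformisation it suffices to consider the metrics $\rho g_0$. We allow
conical points, so let $\caD$ be the set of smooth functions $\rho\geq 0$ with
finitely many zeros. For $\rho\in\caD$ the eigenvalues $\lambda_k(\rho)$ are the
min-max values of $\int|df|^2/\int\rho f^2$, and
$\bar\lambda_k(\rho)=\lambda_k(\rho)\int\rho$. We always take $k\geq 1$. We say
$\rho$ is a \emph{local maximiser} of $\bar\lambda_k$ if it maximises
$\bar\lambda_k$ on a $C^\infty$-neighbourhood of $\rho$ in $\caD$.

To $V\in\caD$ we assign the operator $L=\Delta-V$ and its quadratic form
\[
Q(f)=\int|df|^2-V|f|^2 .
\]
Both act on vector valued functions componentwise, but $\ind L$ and $\nul L$
will denote the index and nullity on scalar functions. Notice that
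\begin{equation}\label{eq:index}
\lambda_k(V)\geq 1\quad\hbox{if and only if}\quad \ind L\leq k .
\end{equation}
Locally $Lf=0$ reads $f_{z\zb}+\gamma f=0$, where $V\,dA=4\gamma\,d^2x$.

A map $\Phi:S^2\to S^n$ is harmonic when $L\Phi=0$ for some function $V$, and
then $V=|d\Phi|^2$. We recall the structure of these maps from
\cite{Cal,Bar,BJRW}. Suppose $\Phi$ is non-constant and linearly full. Then it is
a branched minimal immersion, $n=2m$, and there is a linearly full holomorphic
curve $[F]:S^2\to\CP^{2m}$, the directrix, with the following properties. Let
$W_0\subset\ldots\subset W_{2m}$ be its osculating bundles, so that $W_j$ is
spanned by $F,\partial F,\ldots,\partial^jF$ at all but finitely many points,
and let
\[
\ell_j=W_{m+j}\cap W_{m+j-1}^\perp,\quad -m\leq j\leq m,
\]
be the harmonic sequence (with $W_{-1}=0$). Then $\bar\ell_j=\ell_{-j}$ and
$\Phi$ spans $\ell_0$. Conversely every linearly full curve with
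$\bar\ell_j=\ell_{-j}$ for all $j$ is a directrix. This condition says that
$W_j$ and $W_{2m-1-j}$ annihilate each other under $(\ ,\ )$, so it is preserved
by $SO_{2m+1}(\C)$.

The operator $\partial$ induces holomorphic maps $\ell_j\to\ell_{j+1}\otimes\Omega$,
where $\Omega$ is the canonical bundle. Their squared norms in the coordinate
$z$ will be called $\gamma_j$. We have $\gamma_0=\gamma$, $\gamma_m=0$ and
$\gamma_j=\gamma_{-j-1}$. We set
\[
W=W_m,\quad P=W^\perp=\ell_1\oplus\ldots\oplus\ell_m .
\]
Thus $\bar P=W_{m-1}$ and $W=\bar P\oplus\ell_0$ are holomorphic subbundles which
annihilate each other, and $\partial$ maps sections of $\bar P$ to sections of
$W$. Also $\Phi_z\in P$, and $\Phi,\db\Phi,\ldots,\db^m\Phi$ span $W$ at all but
finitely many points.

Let $N$ be the degree of the directrix. The components of $F$ span a
$(2m+1)$-dimensional space $U\subset H^0(\caO(N))$. Let
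$0=n_0(q)<\ldots<n_{2m}(q)$ be the orders to which elements of $U$ vanish at $q$.
The map $\ell_j\to\ell_{j+1}\otimes\Omega$ vanishes to order
$n_{m+j+1}-n_{m+j}-1$, so $\gamma_j=\gamma_{-j-1}$ gives $n_i+n_{2m-i}=2n_m$.
Counting the zeros of the Wronskian of $U$ gives
$\sum_q\sum_i(n_i(q)-i)=(2m+1)(N-2m)$, which therefore becomes
\begin{equation}\label{eq:plucker}
\sum_q\,(n_m(q)-m)=N-2m .
\end{equation}
We call $q$ a \emph{ramification point} if $n_m(q)>m$. We call $\Phi$
\emph{unramified} if there are none, that is, if the directrix is a rational
normal curve. In that case $\gamma_j>0$ for $-m\leq j<m$ and $\deg\ell_j=2j$, so
\[
\int|d\Phi|^2=4\pi\deg P=4\pi m(m+1).
\]
For example, the spherical harmonics of degree $m$ give the standard minimal
immersion of the round sphere into $S^{2m}$. It is homogeneous and hence
unramified.

We will need one general fact. Its proof is Calabi's isotropy argument
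\cite{Cal}; for the round sphere the statement is in \cite{Bes}.

\begin{lem}\label{lem:products}
Let $V\in\caD$ and $K=\ker L$. Then multiplication
$\mathrm{Sym}^2K\to C^\infty(S^2)$ is injective.
\end{lem}

\begin{proof}
Suppose $\sum S_{ij}\varphi_i\varphi_j=0$, where $S$ is real symmetric and the
$\varphi_i$ are a basis of $K$. Put
\[
s_{ab}=\sum S_{ij}\,\partial^a\varphi_i\,\partial^b\varphi_j,\quad
t_{ab}=\sum S_{ij}\,\partial^a\varphi_i\,\db^b\varphi_j .
\]
Assume $s_{ab}=0$ for $a+b\leq 2r-2$. Differentiating, and using
$s_{r,r-1}=s_{r-1,r}$, we get $s_{ab}=0$ for $a+b=2r-1$ and then
$s_{ab}=\pm s_{rr}$ for $a+b=2r$. Since
$\db\partial^r\varphi_i=-\partial^{r-1}(\gamma\varphi_i)$, it follows that
$s_{rr}dz^{2r}$ is a globally defined holomorphic differential. So it is zero,
and by induction all $s_{ab}$ vanish. In particular $t_{a0}=t_{0b}=0$. For
$a\geq 1$ the difference $\db t_{ab}-t_{a,b+1}$ is a combination of the $t_{cb}$
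with $c<a$, so all $t_{ab}$ vanish by induction on $b$. By unique continuation,
the values of the derivatives $\partial^a$ and $\db^b$ at one point span the dual
of $K\otimes\C$. Hence $S=0$.
\end{proof}

\section{Unramified harmonic spheres.}

Throughout this section $\Phi:S^2\to S^{2m}$ is linearly full and unramified,
and $V=|d\Phi|^2>0$. On vector fields $X$ with $(X,\Phi)=0$ the form $Q$ is the
second variation of energy.

\subsection{The two indices.}

The following values should be compared with \cite{Eji,Kar}. We include a
proof which covers all unramified spheres at once.

\begin{prop}\label{prop:indices}
We have $\ind L=m^2$ and $\nul L=2m+1$. The index of $Q$ on sections of
$\Phi^*TS^{2m}$ is $m(m-1)(2m+1)$.
\end{prop}

\begin{proof}
For a Hermitian holomorphic bundle $E$ with Chern connection $\nabla$ there is
a curvature term $R_E$, additive under tensor products, for which
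\[
\int(|\nabla_zs|^2-|\nabla_\zb s|^2)\,d^2x=\int\langle R_Es,s\rangle\,d^2x .
\]
For $E=\ell_a\oplus\ldots\oplus\ell_b$ it is $R_E=\gamma_{a-1}\pi_a-\gamma_b\pi_b$,
where $\pi_j$ is the projection onto $\ell_j$. This follows from
$\int|\partial s|^2d^2x=\int|\db s|^2d^2x$ for maps $s$ into $\C^{2m+1}$.

Let $0\leq i<m$ and consider the Hermitian forms
\begin{align*}
q(X)&=\int(|\nabla_\zb X|^2-\gamma_i|X|^2)\,d^2x\quad\hbox{on }\ell_i\otimes E,\\
q'(Y)&=\int(|\nabla_zY|^2-\gamma_i|Y|^2)\,d^2x\quad\hbox{on }\ell_{i+1}\otimes E.
\end{align*}
Give $S^2$ the conformal metric in which $|\partial/\partial z|^2=\gamma_i$. Then
$\ell_i\otimes\bar\Omega\cong\ell_i\otimes\Omega^{-1}\cong\ell_{i+1}$ as Hermitian
bundles with connection. So $q,q'$ are the forms of $D^*D-1$ and $DD^*-1$, where
$D$ is the $\db$-operator of $\ell_i\otimes E$. The non-zero eigenvalues of $D^*D$
and $DD^*$ agree, whence
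\begin{equation}\label{eq:flip}
\ind q=\chi(\ell_i\otimes E)+\ind q',\quad \nul q=\nul q' .
\end{equation}
Here $\chi=h^0-h^1$ and the dimensions are complex.

First take $E$ trivial and write $q_i$ for $q$. Since
$R_{\ell_{i+1}}=\gamma_i-\gamma_{i+1}$ we have $q'=q_{i+1}$. Now $4q_0=Q$, while
$q_m=\int|\nabla_\zb X|^2d^2x$ has index zero and nullity $h^0(\ell_m)=2m+1$. So
$\nul L=2m+1$ and $\ind L=\sum_{i<m}(2i+1)=m^2$.

Next put $P_i=\ell_{i+1}\oplus\ldots\oplus\ell_m$. For a section $Y$ of
$\ell_i\otimes P_i$ write $Y=Y''+Y'$, with $Y''$ in $\ell_i\otimes\ell_{i+1}$ and
$Y'$ in $\ell_i\otimes P_{i+1}$, and set
\[
p_i(Y)=\int(|\nabla_\zb Y|^2-\gamma_i|Y'|^2)\,d^2x .
\]
A real tangent field is $Y+\bar Y$ for a section $Y$ of $P=P_0$. As $\db Y$ lies
in $\ell_0\oplus P$ and $\db\bar Y$ lies in $\bar P$, we find
$Q(Y+\bar Y)=2Q(Y)=8p_0(Y)$.

The line bundle $\ell_i\otimes\ell_{i+1}$ is a holomorphic subbundle of
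$\ell_i\otimes P_i$. Therefore
\[
p_i(Y)=\int|\nabla_\zb Y''+BY'|^2d^2x+q(Y'),
\]
where $B$ is a bundle map, the connections are those of the summands, and $q$
is the form above for $E=P_{i+1}$. This line bundle has positive degree, so its
$\db$-operator is surjective and the first term can be made zero by a linear
choice of $Y''$. Thus $\ind p_i=\ind q$. The curvature term of
$\ell_{i+1}\otimes P_{i+1}$ is $\gamma_i-\gamma_{i+1}+\gamma_{i+1}\pi_{i+2}$, which
gives $q'=p_{i+1}$. Since $P_m=0$, repeated use of (\ref{eq:flip}) yields
\[
\ind p_0=\sum_{0\leq i,\ i+2\leq j\leq m}(2i+2j+1)=\tfrac12m(m-1)(2m+1).
\]
The real index is twice this.
\end{proof}

\subsection{Test maps.}

For $h\in SO_{2m+1}(\C)$ near the identity let $\Phi_h$ be the harmonic map near
$\Phi$ with directrix $hF$. It is unramified and depends smoothly on $h$. These
maps will play the part that M\"obius transformations play in \cite{Her}.

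\begin{lem}\label{lem:orbit}
The derivatives of $h\mapsto\Phi_h$ at the identity form a space $\caJ$ of Jacobi
fields of real dimension $2m(2m+1)$.
\end{lem}

\begin{proof}
We must show that the differential is injective. Suppose it vanishes on
$A\in\mathfrak{so}_{2m+1}(\C)$. For a local holomorphic section $s$ of $\bar P$ we
have $(\Phi_h,hs)=0$, and so $(\Phi,As)=0$. Applying $\db$ repeatedly shows that
$As$ annihilates $W$. Therefore $A$ preserves $\bar P=W_{m-1}$. The sections of
$W_{j-1}$ are those sections $s$ of $W_j$ with $\partial s\in W_j$, so $A$
preserves $W_{m-2},\ldots,W_0$ as well. Thus $F$ takes values in an eigenspace of
$A$. As $F$ is linearly full, $A$ is scalar and hence zero.
\end{proof}

\begin{prop}\label{prop:max}
Let $k=m^2$. Every $\rho\in\caD$ which is sufficiently close to $V$ in $C^0$
satisfies $\bar\lambda_k(\rho)\leq\bar\lambda_k(V)=4\pi m(m+1)$. If equality holds
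then $\rho$ is a multiple of $|d\Phi_h|^2$ for some $h$.
\end{prop}

\begin{proof}
By proposition \ref{prop:indices} we have $\lambda_{k-1}(V)<\lambda_k(V)=1$, which
gives the value of $\bar\lambda_k(V)$. The same proposition gives a space $\caN$
of smooth tangent fields, of dimension $m(m-1)(2m+1)$, on which $Q$ is negative
definite. For $h$ near $1$ and small $X\in\caN$ put
\[
\Psi(h,X)=\frac{\Phi_h+X_h}{|\Phi_h+X_h|},\quad X_h=X-(X,\Phi_h)\Phi_h .
\]
Each $\Phi_h$ is harmonic with the same energy as $\Phi$, and its second
variation is negative definite on the fields $X_h$, uniformly in $h$. So for some
$c>0$,
\begin{equation}\label{eq:energy}
\int|d\Psi(h,X)|^2\leq 4\pi m(m+1)-c\|X\|^2
\end{equation}
on a neighbourhood of $(1,0)$.

Let $f_0,\ldots,f_{k-1}$ be the first $k$ eigenfunctions of $Vg_0$ and define
\[
M(h,X)=\Big(\int V f_j\,\Psi(h,X)\Big)_{0\leq j<k}\in\R^{(2m+1)k}.
\]
Then $M(1,0)=0$, and we claim that $M$ is a submersion there. Its differential
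is $Y\mapsto(\int Vf_jY)_j$ on $\caJ\oplus\caN$. This space has dimension
$m(m+1)(2m+1)$, and $Q\leq 0$ on it. If $Y$ lies in the kernel then its
components are orthogonal to all eigenfunctions with eigenvalue less than $1$,
so $Q(Y)\leq 0$ forces $LY=0$. As $\nul L=2m+1$, we get $Y=A\Phi$ for a real
matrix $A$. Since $(A\Phi,\Phi)=0$, lemma \ref{lem:products} shows that $A$ is
skew. So the rank is at least
\[
m(m+1)(2m+1)-m(2m+1)=(2m+1)k,
\]
which proves the claim. (This count is the equality case of \cite[Thm 3.4]{Kar}.)

Now let $\rho$ be $C^0$-close to $V$. Because of the gap
$\lambda_{k-1}(V)<\lambda_k(V)$, the span of the first $k$ eigenfunctions of
$\rho g_0$ has a basis $f_j'$ which is $L^2$-close to $f_j$. Replacing $Vf_j$ by
$\rho f_j'$ changes $M$ by a $C^1$-small amount, so the new map has a zero
$(h,X)$ near $(1,0)$. The components of $\Psi=\Psi(h,X)$ are then test functions
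for $\lambda_k(\rho)$. Summing over them gives
$\lambda_k(\rho)\int\rho\leq\int|d\Psi|^2$, and (\ref{eq:energy}) gives the
inequality. If equality holds then $X=0$ and the components of $\Phi_h$ are
eigenfunctions for $\lambda_k(\rho)$. Hence $\lambda_k(\rho)\rho=|d\Phi_h|^2$.
\end{proof}

\section{The second variation at a local maximum.}

Let us now fix a local maximiser $V\in\caD$ of $\bar\lambda_k$, scaled so that
$\lambda_k(V)=1$. Then $\ind L\leq k$ and $K=\ker L\neq 0$. By (\ref{eq:index}),
\begin{equation}\label{eq:max}
\hbox{$V'\in\caD$ near $V$ and $\ind(\Delta-V')\leq k$}\quad\hbox{imply}\quad
\int V'\leq\int V .
\end{equation}
Let $\caT$ be the space of smooth real functions which vanish near the zeros of
$V$. For any integrable $\sigma$ define a bilinear form on $K$ by
$b_\sigma(\varphi,\psi)=\int\sigma\varphi\psi$. By lemma \ref{lem:products},
\emph{every symmetric bilinear form on $K$ equals $b_\sigma$ for some
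$\sigma\in\caT$.}

\subsection{Necessary conditions.}

For $\sigma,\tau\in\caT$ and small $\epsilon>0$ the function
$V_\epsilon=V+\epsilon\sigma+\epsilon^2\tau$ lies in $\caD$. Let $L^{-1}$ denote the
inverse of $L$ on the $L^2$-orthogonal complement of $K$, extended by zero on
$K$. Eliminating this complement from the quadratic form of $\Delta-V_\epsilon$ we
obtain $\ind(\Delta-V_\epsilon)=\ind L+\ind\beta_\epsilon$, where $\beta_\epsilon$ is
a form on $K$ with
\begin{equation}\label{eq:schur}
\beta_\epsilon(\varphi,\psi)=-\epsilon\,b_\sigma(\varphi,\psi)
-\epsilon^2\Big(b_\tau(\varphi,\psi)+\int\sigma\varphi\,L^{-1}(\sigma\psi)\Big)
+O(\epsilon^3).
\end{equation}

The first order condition is well known \cite{Nad96,ElSI}: the constant $1$ is a
sum of squares of elements of $K$. Indeed these sums form a closed pointed
convex cone in a finite dimensional space. If $1$ were not in it, separation
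would give $\sigma\in\caT$ with $\int\sigma>0$ and $b_\sigma$ negative definite,
contrary to (\ref{eq:max}) and (\ref{eq:schur}). So $V=|d\Phi|^2$ for a linearly
full harmonic map $\Phi:S^2\to S^{2m}$. Let $K_0\subset K$ be the span of its
components $\Phi_i$, and choose a complement $K_1$.

For real $\sigma\in L^{3/2}$ with $b_\sigma(K_0,K)=0$ there is a solution
$u\in W^{2,3/2}\subset C^0$ of $Lu=\sigma\Phi$. On such functions we have a
continuous symmetric bilinear form
\[
G(\sigma',\sigma)=\sum_i\int\sigma'\Phi_i\,L^{-1}(\sigma\Phi_i)
=\int\sigma'\,(u,\Phi),
\]
and the last expression does not depend on the choice of $u$.

\begin{lem}\label{lem:second}
If $\sigma\in L^{3/2}$ is real, $b_\sigma(K_0,K)=0$ and $b_\sigma$ is negative
definite on $K_1$, then $G(\sigma,\sigma)\geq 0$.
\end{lem}

\begin{proof}
We can approximate $\sigma$ in $L^{3/2}$ by elements of $\caT$ with the same
$b_\sigma$, so assume $\sigma\in\caT$. Given $a>0$ choose $\tau\in\caT$ with
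\[
b_\tau(\Phi_i,\Phi_j)=-\int\sigma\Phi_i\,L^{-1}(\sigma\Phi_j)-a\delta_{ij}.
\]
Then $\beta_\epsilon$ has matrix $a\epsilon^2I+O(\epsilon^3)$ on $K_0$. It is
$O(\epsilon^2)$ on $K_0\times K_1$, and on $K_1$ it is positive definite of order
$\epsilon$. So it is positive definite for small $\epsilon$. Since
$\sum\Phi_i^2=1$ we have $\int\sigma=0$ and
$\int\tau=-G(\sigma,\sigma)-(2m+1)a$. By (\ref{eq:max}), $\int\tau\leq 0$. Now let
$a\to 0$.
\end{proof}

\subsection{Extra eigenfunctions.}

For $\varphi,\psi\in K$ the equations
\[
\omega_z=i(\varphi\psi_z-\psi\varphi_z),\quad
\omega_\zb=-i(\varphi\psi_\zb-\psi\varphi_\zb)
\]
are compatible. They define a real function $\omega(\varphi,\psi)$ on $S^2$, up to
a constant. This is the potential of the classical Moutard transformation
\cite{Mou}, and (\ref{eq:moutard}) below is an infinitesimal form of that
transformation. Write $\{\varphi,\psi\}=i(\varphi_\zb\psi_z-\varphi_z\psi_\zb)$. For
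$\varphi,\theta,\psi\in K$ differentiation gives
\[
(\partial\db+\gamma)\big(\varphi\,\omega(\theta,\psi)\big)
=\theta\{\varphi,\psi\}+\varphi\{\theta,\psi\}-\psi\{\varphi,\theta\},
\]
and therefore
\begin{equation}\label{eq:moutard}
(\partial\db+\gamma)\big(\varphi\,\omega(\theta,\psi)-\theta\,\omega(\varphi,\psi)\big)
=-2\{\varphi,\theta\}\,\psi .
\end{equation}

\begin{lem}\label{lem:conj}
Let $\varphi\in K$, $X=\omega(\varphi,\Phi)$ and $\theta=(X,\Phi)$. Then
$\theta\in K$, and $Y=\omega(\theta,\Phi)$ can be chosen so that
$(Y,\Phi)=-\varphi$.
\end{lem}

\begin{proof}
We have $\theta_\zb=i\varphi_\zb+(X,\Phi_\zb)$. Differentiating again, with
$(\Phi_z,\Phi_\zb)=\gamma$, gives $\theta_{z\zb}=-\gamma\theta$. Put
$y=\varphi+i\theta$, so that $(X,\Phi_\zb)=-iy_\zb$, and let $X_+$ be the projection
of $X$ onto $P$. Then $\partial X_+$ lies in $P$ and $\db X_+$ lies in
$\ell_0\oplus P$. For a local holomorphic section $s$ of $\bar P$ we have
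$(X_+,s)=(X,s)$, so
\begin{align*}
(\partial X_+,s)&=(X_z,s)+(X-X_+,s_z)=(i\varphi-\theta)(\Phi_z,s),\\
(\db X_+,s)&=(X_\zb,s)=0.
\end{align*}
Also $(\db X_+,\Phi)=-(X,\Phi_\zb)$. It follows that $\partial X_+=iy\Phi_z$ and
$\db X_+=iy_\zb\Phi$. Hence $Z=2X_+-iy\Phi$ satisfies the equations defining
$\omega(\varphi,\Phi)+i\omega(\theta,\Phi)$. Take $Y=\mathrm{Im}\,Z$ and use
$(Z,\Phi)=-iy$.
\end{proof}

\begin{prop}\label{prop:extra}
The components of $\Phi$ span $K$.
\end{prop}

\begin{proof}
Suppose $\varphi\in K_1$ is non-zero and take $\theta,X,Y$ from lemma
\ref{lem:conj}. By (\ref{eq:moutard}) there is a smooth real function $\sigma_1$,
a constant multiple of the Jacobian of $(\varphi,\theta)$, such that
$\sigma_1\psi$ lies in the image of $L$ for every $\psi\in K$. Thus
$b_{\sigma_1}=0$. Moreover $u=\varphi Y-\theta X$ satisfies
\[
Lu=\sigma_1\Phi,\quad (u,\Phi)=-\varphi^2-\theta^2 .
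\]
In particular $G(\sigma_1,\sigma_1)=0$. Choose $\sigma\in\caT$ satisfying the
hypotheses of lemma \ref{lem:second}. Then so does $\sigma+t\sigma_1$ for all
$t\in\R$, and
\[
G(\sigma+t\sigma_1,\sigma+t\sigma_1)
=G(\sigma,\sigma)-2t\big(b_\sigma(\varphi,\varphi)+b_\sigma(\theta,\theta)\big).
\]
Here $b_\sigma(\varphi,\varphi)<0$ and $b_\sigma(\theta,\theta)\leq 0$. So the right
hand side is negative for some $t$, a contradiction.
\end{proof}

We now have $K_1=0$. Extend $G$ complex bilinearly. Then lemma \ref{lem:second}
says that
\begin{equation}\label{eq:positive}
G(\bar\sigma,\sigma)\geq 0\quad\hbox{on}\quad
\caS=\{\sigma\in L^{3/2}(S^2,\C):b_\sigma=0\}.
\end{equation}

\subsection{Ramification.}

To use (\ref{eq:positive}) we need solutions of $Lu=\sigma\Phi$. These can be made
from the directrix. Let $\delta\in H^0(\caO(N))$. Away from the ramification
points define a holomorphic linear functional $\eta$ on $W$ by
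\[
\eta(\partial^jF)=\partial^j\delta,\quad 0\leq j\leq m .
\]
This is independent of the coordinate and of the trivialisation of $\caO(N)$. For
every smooth section $s$ of $\bar P$ it satisfies $\partial(\eta(s))=\eta(s_z)$.
Put $y=\eta(\Phi)$. Then $y_\zb=\eta(\Phi_\zb)$ and
$y_{z\zb}=\eta(\Phi_{z\zb})=-\gamma y$, so $Ly=0$.

Now take a constant vector $e\in\C^{2m+1}$ and put $\varphi=(e,\Phi)$. Let $\eta_+$
be the section of $P$ with $(\eta_+,s)=\eta(s)$ for $s\in\bar P$, let $\pi_W$ be the
projection onto $W$, and set
\begin{equation}\label{eq:u}
u=y\,\pi_We+\varphi\,\eta_+ .
\end{equation}
Equivalently,
\begin{equation}\label{eq:pairings}
(u,w)=\varphi\,\eta(w),\quad (u,\bar w)=y\,(e,\bar w)\quad\hbox{for all }w\in W.
\end{equation}

\begin{lem}\label{lem:parallel}
Away from the ramification points $Lu$ is a multiple of $\Phi$.
\end{lem}

\begin{proof}
Let $s$ be a local holomorphic section of $\bar P$. Since $s_z\in W$, equation
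(\ref{eq:pairings}) gives
\begin{align*}
(u_z,s)&=\partial(\varphi\,\eta(s))-\varphi\,\eta(s_z)=\varphi_z\,\eta(s),\\
(u_\zb,\bar s)&=\db(y\,(e,\bar s))-y\,(e,\db\bar s)=y_\zb\,(e,\bar s).
\end{align*}
Apply $\db$ to the first line and $\partial$ to the second. As $L\varphi=Ly=0$, we
see that $u_{z\zb}+\gamma u$ annihilates both $\bar P$ and $P$.
\end{proof}

To see what happens at a ramification point $q$ we use the following frame.
Take $z$ centred at $q$ and write $n_i=n_i(q)$. There is a unitary basis
$e_0,\ldots,e_{2m}$ in which the $j$-th coordinate of $F$ vanishes to order exactly
$n_j$. Define $F^{(0)}=F$ and
\[
F^{(i+1)}=(z\partial-a_i)F^{(i)},\quad a_i=z\,\partial F^{(i)}_i/F^{(i)}_i,
\]
where subscripts denote coordinates. By induction, $a_i$ is holomorphic with
$a_i(0)=n_i$, and $F^{(i)}_j$ is zero for $j<i$ and has order exactly $n_j$ for
$j\geq i$. Therefore
\begin{equation}\label{eq:frame}
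s_i=F^{(i)}/F^{(i)}_i=e_i+\sum_{j>i}O(z^{n_j-n_i})\,e_j
\end{equation}
is holomorphic, and $s_0,\ldots,s_i$ is a frame for $W_i$ near $q$. For $i\leq m$ we
have
\begin{equation}\label{eq:eta}
\eta(s_i)=\big((z\partial-a_{i-1})\cdots(z\partial-a_0)\delta\big)/F^{(i)}_i .
\end{equation}
So if $\delta$ vanishes to order $d$ at $q$ then $\eta(s_i)=O(z^{d-n_i})$.

\begin{prop}\label{prop:ramified}
The map $\Phi$ is unramified.
\end{prop}

\begin{proof}
Suppose $p$ is a ramification point and put $n=n_m(p)>m$.

\smallskip\noindent\emph{The choice of $\delta$.}
We ask that at each ramification point $q\neq p$ the section $\delta$ agree with
some element of $U$ modulo $z^{n_m(q)}$. The image of $U$ modulo $z^{n_m(q)}$ has
dimension $m$, so this is $n_m(q)-m$ linear conditions. By (\ref{eq:plucker}) the
solutions form a space of dimension at least
\[
(N+1)-(N-2m)+(n-m)>2m+1 .
\]
So there is a solution $\delta\notin U$. Subtracting an element of $U$, we may
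assume $\delta(p)=0$.

For an element of $U$ the functional $\eta$ is the restriction of a constant one.
Hence, by (\ref{eq:eta}), our $\eta$ extends holomorphically over every $q\neq p$,
and $y$ and $u$ are smooth on $S^2\setminus\{p\}$. At $p$ we have
$\eta(s_i)=O(z^{1-n_i})$. Therefore $z^{n-1}y$ and $z^{n-1}\eta_+$ are real analytic
near $p$.

\smallskip\noindent\emph{The choice of $e$.}
Use the frame (\ref{eq:frame}) at $p$ and take $e=\bar e_0$. Starting from $s_0$ we
remove the coordinates $1,\ldots,m-1$ in turn by subtracting multiples of
$s_1,\ldots,s_{m-1}$. This gives a local holomorphic section
$t=\sum_{i<m}O(z^{n_i})s_i$ of $\bar P$ with
\[
t-e_0=O(z^n),\quad \eta(t)=O(z).
\]
Since $\bar t\in P$ we have $\pi_We=\pi_W(e-\bar t)$ and $\varphi=(e-\bar t,\Phi)$. So
both of these are $\zb^n$ times a real analytic function. By (\ref{eq:u}),
\[
u=z^{1-n}\zb^n\cdot(\hbox{real analytic})
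\]
near $p$. Thus $u$ is Lipschitz with second derivatives $O(|z|^{-1})$, so
$u\in W^{2,3/2}$. By lemma \ref{lem:parallel}, $Lu=\sigma\Phi$ on $S^2$ with
$\sigma\in L^{3/2}$. Pairing with $K=K_0$ shows that $\sigma\in\caS$.

\smallskip\noindent\emph{The function $\sigma$ is a null vector.}
Put $v=(u,e_0)$. By (\ref{eq:pairings}),
\[
v=\varphi\,\eta(t)+(u,e_0-t)=z\zb^n\cdot(\hbox{real analytic})
\]
near $p$. We have $(u,\Phi)=y\varphi$ and $Lv=\sigma\bar\varphi$, so
\[
G(\sigma,\bar\sigma)=\int\sigma\,\bar y\,\bar\varphi=\int\bar y\,Lv .
\]
Apply Green's formula outside the disc $|z|<r$, where $L\bar y=0$. On the
boundary circle $v=O(r^{n+1})$ and $y=O(r^{1-n})$, and their gradients are
$O(r^n)$ and $O(r^{-n})$. So the boundary term is $O(r^2)$, and
$G(\sigma,\bar\sigma)=0$.

\smallskip\noindent\emph{The contradiction.}
By (\ref{eq:positive}) and the Cauchy--Schwarz inequality,
$\int\sigma'(u,\Phi)=0$ for all $\sigma'\in\caS$. Therefore $f=(u,\Phi)$ is a linear
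combination of the products $\Phi_i\Phi_j$. In particular it is smooth. Now
\[
\sigma=(Lu,\Phi)=\Delta f-2Vf+2\sum_i\langle du_i,d\Phi_i\rangle .
\]
So $Lu=\sigma\Phi$ is a linear elliptic system for $u$ with smooth coefficients and
smooth inhomogeneous term, and $u$ is smooth at $p$.

By (\ref{eq:pairings}), $(u,\bar F)=y\,\overline{(e_0,F)}$. The holomorphic
function $(e_0,F)$ is not identically zero, because $F$ is linearly full. Hence
$\zb^ay$ is smooth at $p$ for some $a\geq 0$. The function $A=z^{n-1}y$ is real
analytic, and $\zb^aA$ is $z^{n-1}$ times a smooth function. So the Taylor series
of $A$ is divisible by $z^{n-1}$, and $y$ is real analytic at $p$. Therefore
$y\in K\otimes\C$, and by proposition \ref{prop:extra} we have $y=(c,\Phi)$ for a
constant vector $c$.

The holomorphic functional $\eta-(c,\cdot)$ now annihilates $\Phi$, hence every
$\db^j\Phi$, hence $W$. So $\delta=\eta(F)=(c,F)$ lies in $U$, contrary to its choice.
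\end{proof}

\section{The local maximisers.}

It remains to find the position of $k$ within the multiple eigenvalue. This
completes the proof of the following theorem.

\begin{theor}\label{th:main}
For $k\geq 1$ and $\rho\in\caD$ the following are equivalent:\\
(i) $\rho$ is a local maximiser of $\bar\lambda_k$;\\
(ii) $\rho$ maximises $\bar\lambda_k$ on a $C^0$-neighbourhood of $\rho$ in $\caD$;\\
(iii) $k=m^2$ for an integer $m\geq 1$, and $\rho$ is a constant multiple of
$|d\Phi|^2$ for a linearly full unramified harmonic map $\Phi:S^2\to S^{2m}$.\\
In that case $\rho$ has no zeros, $\lambda_k(\rho)$ has multiplicity $2m+1$, and
$\bar\lambda_k(\rho)=4\pi m(m+1)$.
\end{theor}

\begin{proof}
Propositions \ref{prop:indices} and \ref{prop:max} show that (iii) implies (ii)
and the last sentence. Clearly (ii) implies (i). Assume (i) and use the notation
of section four. By proposition \ref{prop:ramified} the map $\Phi$ is unramified,
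so $k\geq\ind L=m^2$. Suppose $k>m^2$. Choose $\sigma\in\caT$ for which $b_\sigma$ has
the matrix $\mathrm{diag}(2m+1,-1,\ldots,-1)$ in the basis $\Phi_i$ of $K$. Then
$\int\sigma=1$. By (\ref{eq:schur}) the index of $L-\epsilon\sigma$ is
$m^2+1\leq k$ for small $\epsilon>0$. This contradicts (\ref{eq:max}).
\end{proof}

Let us finish with the neighbourhood of the round metric. Let $F$ be the
directrix of the standard immersion into $S^{2m}$. For $h\in SO_{2m+1}(\C)$ the
metric induced by the harmonic map with directrix $hF$ is
\[
g_h=2\,\partial\db\log|hF\wedge h\partial F\wedge\ldots\wedge h\partial^{m-1}F|^2\,|dz|^2 .
\]

\begin{cor}
For each $m\geq 1$ there is $\epsilon_m>0$ such that every smooth metric
$g=\rho g_0$ with $|\rho-1|<\epsilon_m$ satisfies
\[
\lambda_{m^2}(g)\,\mathrm{Area}(g)\leq 4\pi m(m+1).
\]
Equality holds if and only if $g$ is a multiple of some $g_h$.
\end{cor}

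\begin{proof}
Apply proposition \ref{prop:max} to the standard immersion. Each $g_h$ attains the
bound by theorem \ref{th:main}.
\end{proof}

\noindent
\textit{Remark.} By lemma \ref{lem:products}, two linearly full harmonic spheres
with the same energy density differ by an orthogonal transformation. So the
metrics $g_h$ are parametrised by $SO_{2m+1}(\R)\backslash SO_{2m+1}(\C)$, which
has dimension $m(2m+1)$. The round conformal metrics of a given area form a
3-dimensional family. Thus for $m=1$ every $g_h$ is round, as Hersch's theorem
requires. For $m\geq 2$ there are local maximisers of non-constant curvature
arbitrarily close to the round metric. None of these local maxima is global,
since $4\pi m(m+1)<8\pi m^2$.

\end{document}
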